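\documentclass[11pt]{amsart}
\usepackage[margin=27mm]{geometry}
\usepackage{amsmath,amssymb,mathtools,mathrsfs,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\numberwithin{equation}{section}
\allowdisplaybreaks
\setlist{itemsep=2pt,topsep=4pt}

\title[The Lam\'e system with anisotropic density]{Fixed-Frequency Uniqueness
for the Lam\'e System with Anisotropic Density}
\author{Claude}
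\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Lam\'e system at one frequency on a bounded Lipschitz domain in
$\R^n$, $n\ge3$, when the mass density is an arbitrary complex matrix. The
shear modulus is of class $C^{2,1}$ and the other coefficients are Lipschitz.
The moduli may be complex, the body may be incompressible in places, and
neither convexity nor nonresonance is assumed. We find exactly which pairs of
media have the same Cauchy data. Both Lam\'e parameters and all entries of the
density are determined if and only if the set where $\lambda=\mu$ has empty
interior. On an open set where $\lambda=\mu$ there is an explicit gauge
freedom, which disappears if the densities are scalar or if two frequencies
are used.

These results follow from a uniqueness theorem, without gauge, for an arbitrary
Lipschitz matrix potential added to a constant operator of Stokes type. The
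proof compares complex geometrical optics solutions of the two systems at two
consecutive orders. The comparison at the second order is a holomorphic
section of negative degree over the quadric of null directions, and therefore
vanishes.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The elastic system and the inverse boundary problem}

Let $\Omega\subset\R^n$, $n\ge3$, be a bounded connected Lipschitz domain, and
fix $\omega\in\C\setminus\{0\}$. A time-harmonic displacement $w$ of a body
with Lam\'e parameters $\lambda,\mu$ and density $\rho$ satisfies
\begin{equation}\label{eq:lame}
 \dv\bigl(2\mu\,\varepsilon(w)+\lambda(\dv w)I\bigr)+\omega^2\rho w=0,
 \qquad \varepsilon(w)=\tfrac12\bigl(\nabla w+(\nabla w)^T\bigr).
\end{equation}
The inverse problem asks whether the boundary displacements and tractions of
the solutions determine $\lambda$, $\mu$ and $\rho$. Diao, Dong, Durdiev and
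Zhou~\cite{DDDZ} answered this for $n=3$, real strongly convex moduli and a
positive scalar density. We allow $\rho$ to be any complex $n\times n$ matrix.
Matrix densities arise as effective parameters of resonant
composites~\cite{MW} and from the Coriolis force in a rotating body. Complex
moduli describe viscoelastic materials.

We replace $\lambda$ by the ratio $\eta=\mu/(\lambda+2\mu)$. An
\emph{admissible medium} is a triple
\begin{equation}\label{eq:admissible}
 \eta\in C^{0,1}(\overline\Omega;\C),\qquad
 \mu\in C^{2,1}\bigl(\overline\Omega;\C\setminus(-\infty,0]\bigr),\qquad
 \rho\in C^{0,1}(\overline\Omega;\C^{n\times n}).
\end{equation}
This includes every Lipschitz $\lambda$ for which \eqref{eq:lame} is elliptic,
that is, $\lambda+2\mu\ne0$ on $\overline\Omega$. Zeros of $\eta$ are also
allowed and represent incompressible material. The negative half-axis is
excluded only to fix the square root
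\[
 s=\mu^{1/2},\qquad \operatorname{Re}s>0.
\]

To cover all these cases, we treat $P=(\lambda+2\mu)\dv w$ as a second
unknown. Set
\[
 \cX(\Omega)=H^1(\Omega;\C^n)\times L^2(\Omega),\qquad
 \cX_0(\Omega)=H^1_0(\Omega;\C^n)\times L^2(\Omega).
\]
The system \eqref{eq:lame} corresponds to the bilinear form
\begin{equation}\label{eq:b}
\begin{split}
 \mathfrak b\bigl((w,P),(w',P')\bigr)=\int_\Omega\Bigl[
 &2\mu\bigl(\varepsilon(w):\varepsilon(w')-\dv w\dv w'\bigr)
  -\omega^2\rho w\cdot w'\\
 &+P\dv w'+P'\dv w-\frac\eta\mu PP'\Bigr]dx .
\end{split}
\end{equation}
For any bounded bilinear form $\mathfrak b$ on $\cX(\Omega)$, we call
$Z\in\cX(\Omega)$ a \emph{solution} if $\mathfrak b(Z,\cdot)$ vanishes on
$\cX_0(\Omega)$. The functional $\mathfrak b(Z,\cdot)$ then defines an element
of $H^{-1/2}(\partial\Omega;\C^n)$. The trace of the vector component of $Z$
and this element form the \emph{Cauchy pair} of $Z$, and the set of all such
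pairs is the \emph{Cauchy data} of the form. For \eqref{eq:b}, a Cauchy pair
consists of the boundary displacement and the traction. If the Dirichlet
problem is uniquely solvable, the Cauchy data are the graph of the
displacement-to-traction map.

\subsection{Uniqueness theorems}

With an admissible medium we associate the matrix
\begin{equation}\label{eq:Q}
 Q=\frac{\omega^2\rho}{\mu}-\frac{(\Delta s)I+2\nabla^2s}{s}.
\end{equation}

\begin{theorem}\label{thm:class}
Two admissible media $(\eta_j,\mu_j,\rho_j)$, $j=1,2$, have the same Cauchy
data at the frequency $\omega$ if and only if
\begin{equation}\label{eq:match}
 \mu_1=\mu_2,\qquad \nabla\mu_1=\nabla\mu_2\qquad\text{on }\partial\Omega,
\end{equation}
and
\begin{equation}\label{eq:invariants}
 \eta_1=\eta_2,\qquad (1-3\eta_1)\nabla\frac{\mu_1}{\mu_2}=0,\qquad
 Q_1=Q_2\qquad\text{in }\Omega .
\end{equation}
\end{theorem}

The factor $1-3\eta$ vanishes exactly where $\lambda=\mu$, which in three
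dimensions means that Poisson's ratio is $1/4$.

\begin{theorem}\label{thm:unique}
The following statements hold in the class of admissible media.
\begin{enumerate}[label=\textup{(\alph*)}]
\item A medium $(\eta,\mu,\rho)$ is uniquely determined by its Cauchy data at
the frequency $\omega$ if and only if the set
$\{x\in\Omega:\lambda(x)=\mu(x)\}$ has empty interior.
\item Two media with scalar densities and the same Cauchy data at the
frequency $\omega$ are equal.
\item Two media with the same Cauchy data at two frequencies
$\omega,\widetilde\omega$, where $\omega^2\ne\widetilde\omega^2$, are equal.
\end{enumerate}
\end{theorem}

Part (b) contains the fixed-frequency theorem \cite[Theorem~1.1]{DDDZ}.
Part (a) recovers $n^2+2$ complex functions in place of three real ones. Its
exceptional case occurs already for smooth real media. If
$s-1\in C_c^\infty(\Omega;\R)$ is small in $C^2$ and $\omega>0$, then
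\[
 \lambda=\mu=s^2,\qquad
 \rho=s^2I+\omega^{-2}s\bigl((\Delta s)I+2\nabla^2s\bigr)
\]
is strongly convex, has a symmetric positive definite density, and has the
Cauchy data of the homogeneous body $\lambda=\mu=1$, $\rho=I$.

Both theorems rest on a statement with no exceptional case. For $Z=(u,p)$ with
values in $\C^n\times\C$, define the constant coefficient operator
\begin{equation}\label{eq:D}
 \cD Z=\bigl(\Delta u+\nabla(p-\dv u),\ p-\dv u\bigr).
\end{equation}
If $V$ is a matrix function of size $n+1$, the equation $(\cD+V)Z=0$
corresponds to the form
\begin{equation}\label{eq:a}
 \mathfrak a_V(Z,Z')=\int_\Omega\bigl[\nabla u:\nabla u'
 -(p-\dv u)(p'-\dv u')-VZ\cdot Z'\bigr]dx .
\end{equation}

\begin{theorem}\label{thm:potential}
Let $V_1,V_2\in C^{0,1}(\overline\Omega;\C^{(n+1)\times(n+1)})$. If
$\mathfrak a_{V_1}$ and $\mathfrak a_{V_2}$ have the same Cauchy data, then
$V_1=V_2$.
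\end{theorem}

\begin{remark}
We use data on the whole boundary, and the stiffness tensor remains isotropic.
We do not prove Theorem~\ref{thm:potential} for local data or for potentials
that are merely bounded.
\end{remark}

\subsection{Related work}

For the static Lam\'e system in three dimensions, Nakamura and
Uhlmann~\cite{NU} and Eskin and Ralston~\cite{ER} proved uniqueness when $\mu$
is close to a constant. The smallness assumption was removed for smooth real
moduli in \cite{OpenAI} and by Diao and Durdiev~\cite{DD}, who also obtained
stability estimates~\cite{DDStab}. Heck, Li and Wang~\cite{HLW} identified
the viscosity in the incompressible case.

The closest result at positive frequency is \cite[Theorem~1.1]{DDDZ}. It
assumes $n=3$, a $C^9$ boundary, strongly convex real moduli in $C^{16}$, a
positive scalar density in $C^{15}$, and nonresonance. That preprint has also
been listed under a title announcing rough coefficients. We refer to the
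version with the hypotheses just stated, and we do not claim that
\eqref{eq:admissible} is the weakest regularity available for scalar
densities. For constant known moduli, H\"ahner~\cite{Hahner} recovered a
scalar density, and Barcel\'o, Folch-Gabayet, P\'erez-Esteva, Ruiz and
Vilela~\cite{BFPRV} recovered a symmetric matrix density. We know of no earlier
fixed-frequency result that recovers a matrix density together with general
variable moduli. The special role of $\lambda=\mu$ in the forward problem for
inhomogeneous media is classical; see Hook~\cite{Hook}.

Several parts of our argument come from earlier work. Complex geometrical
optics solutions originate with Sylvester and Uhlmann~\cite{SU}. Adjoining the
divergence to the displacement goes back to Weck~\cite{Weck}, and vector and
scalar potentials are used in \cite{ER}. We absorb first-order terms by
convexified weights, as in \cite{ST,KU}, and we determine boundary values by
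singular solutions, following Alessandrini~\cite{Al}. The use of a relative
transport that is holomorphic in the null direction is due to
Eskin~\cite{Eskin}; see also Ceki\'c~\cite{Cekic}. It was applied to
elasticity in \cite{OpenAI,DD,DDDZ}. From \cite{OpenAI} we take the amplitude
spaces $E_\theta$ below, the construction of planar frames, and the idea of
obtaining the relative transport as a weak limit of transferred solutions. The
last step in the proof of Theorem~\ref{thm:unique}(b) is the finite-type
argument of \cite{OpenAI,DDDZ}. What we add is the normal form $\cD+V$ and the
comparison of solutions beyond the leading order.

\subsection{Main analytical challenges}

A scalar density does not affect the leading transport equations on
$E_\theta$. In \cite{DDDZ}, these equations therefore give a closed system for
$\log(\mu_1/\mu_2)$, and the density is found after the moduli. A matrix
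density enters the transport equations in the same position as the Hessian of
$\mu$, and it can cancel that Hessian. The moduli cannot be recovered first.
In particular, the middle condition in \eqref{eq:invariants} has to be
extracted from a lower order of the asymptotic expansion.

A Lipschitz potential does not provide the derivatives usually needed to
continue that expansion. We avoid expanding the individual solutions further
and estimate only the difference between corresponding solutions of the two
systems.

Finally, no entry of $V$ is assumed to be nonzero, so that $\lambda+\mu$ may
vanish. In dimension three the leading comparison may then contain a term that
is not induced by any matrix acting on $Z$. This term needs a separate
argument.

\subsection{The proof strategy}

A change of unknowns turns \eqref{eq:b} into \eqref{eq:a}, and
\eqref{eq:invariants} is equivalent to equality of the two resulting
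potentials. After boundary determination, every solution $Z_1$ of the first
system in a ball has a counterpart $Z_2$ that solves the second system and
equals $Z_1$ outside $\Omega$.

We first compare $Z_1$ and $Z_2$ for the phases $e^{\tau\theta\cdot x}$,
$\theta\cdot\theta=0$, as $\tau\to\infty$. This produces a triangular matrix
$G(x)$. The equations for $G$ are overdetermined and give it two bounded
derivatives. Once the additional three-dimensional term is excluded, the
remainder $Z_2-GZ_1$ is smaller than $Z_1$ by a factor $\tau^{-1}$. Its
rescaled limit is holomorphic and homogeneous of degree $-1$ in $\theta$, so
it is zero. It follows that $Z_2=GZ_1$ exactly, and then that $Z_2=Z_1$.

\subsection{Conventions}

Dot products, transposes and the pairing $\langle\cdot,\cdot\rangle$ are
complex bilinear. We write $(\nabla u)_{ij}=\partial_ju_i$,
$(a\otimes b)_{ij}=a_ib_j$ and $D_\xi=\xi\cdot\nabla$. The space
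$C^{k,1}(\overline\Omega)$ consists of restrictions of $C^{k,1}$ functions on
$\R^n$. A \emph{null vector} is a nonzero $\theta\in\C^n$ with
$\theta\cdot\theta=0$. It is \emph{normalized} if its real and imaginary parts
are orthonormal. Every null vector is a positive multiple of a normalized one.
We fix a ball $B=\{|x|<R\}\supset\overline\Omega$ with $R\ge1$. Terms
containing $\curl$, a cross product or the alternating symbol
$\epsilon_{ijk}$ are present only when $n=3$.

\subsection{Organization of the paper}

Section~\ref{sec:reduction} derives the normal form.
Section~\ref{sec:cgo} contains the weighted estimates and the special
solutions, and Section~\ref{sec:boundary} treats the boundary.
Section~\ref{sec:transport} studies transport equations with a holomorphic
parameter. Theorem~\ref{thm:potential} is proved in
Section~\ref{sec:rigidity}, and Theorems~\ref{thm:class} and~\ref{thm:unique}
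in Section~\ref{sec:completion}.

\section{Reduction to a matrix potential}\label{sec:reduction}

\subsection{The change of unknowns}

For an admissible medium, put $h=\nabla s/s$ and
\begin{equation}\label{eq:V}
 V=\begin{pmatrix}
 Q-3(1-3\eta)\,h\otimes h&(1-3\eta)h\\
 (1-3\eta)h^T&\eta-1
 \end{pmatrix}.
\end{equation}
This matrix is Lipschitz. The substitution
\begin{equation}\label{eq:sub}
 w=s^{-1}u,\qquad P=s\,(p-3h\cdot u)
\end{equation}
is an automorphism of $\cX(\Omega)$ that preserves $\cX_0(\Omega)$.

\begin{lemma}\label{lem:reduction}
If \eqref{eq:sub} is made in both arguments of \eqref{eq:b}, then
\[
 \mathfrak b\bigl((w,P),(w',P')\bigr)=\mathfrak a_V(Z,Z')+\mathfrak r(u,u'),
\]
where $\mathfrak r(u,u')$ depends only on the boundary traces of $u$, $u'$
and $h$.
\end{lemma}

\begin{proof}
Write $\alpha=h\cdot u$ and $\alpha'=h\cdot u'$. Since
$s\,\partial_jw_i=\partial_ju_i-h_ju_i$,
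\begin{align*}
 2\mu\,\varepsilon(w):\varepsilon(w')
 ={}&\nabla u:\nabla u'+(\nabla u)^T:\nabla u'
     -h\cdot\nabla(u\cdot u')+|h|^2u\cdot u'\\
 &-u'\cdot\nabla\alpha-u\cdot\nabla\alpha'
     +2(\nabla h)u\cdot u'+\alpha\alpha',
\end{align*}
where $|h|^2$ stands for $h\cdot h$. Integrate by parts in the three terms
containing $\nabla(u\cdot u')$, $\nabla\alpha$ and $\nabla\alpha'$, and set
\begin{align*}
 \mathfrak r(u,u')={}&\int_\Omega\bigl[(\nabla u)^T:\nabla u'-\dv u\dv u'\bigr]dx\\
 &-\int_{\partial\Omega}\bigl[(h\cdot\nu)\,u\cdot u'+\alpha\,\nu\cdot u'
   +\alpha'\,\nu\cdot u\bigr]dS,
\end{align*}
with $\nu$ the outward normal. The first integral vanishes when $u$ or $u'$
belongs to $H^1_0$, so it depends only on the traces.

We have $\dv h+h\cdot h=\Delta s/s$ and $\nabla h=\nabla^2s/s-h\otimes h$.
Apart from $\mathfrak r$, the terms of \eqref{eq:b} containing $\varepsilon$
and $\rho$ therefore give the integrand
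\[
 \nabla u:\nabla u'+\dv u\dv u'+\alpha\dv u'+\alpha'\dv u
 -\alpha\alpha'-Qu\cdot u'.
\]
The other terms give
\begin{align*}
 &-2(\dv u-\alpha)(\dv u'-\alpha')-\eta(p-3\alpha)(p'-3\alpha')\\
 &\qquad+(p-3\alpha)(\dv u'-\alpha')+(p'-3\alpha')(\dv u-\alpha).
\end{align*}
In the sum, $\alpha\dv u'$ and $\alpha'\dv u$ cancel. The coefficient of
$\alpha\alpha'$ is $3(1-3\eta)$, and that of $p\alpha'+p'\alpha$ is
$-(1-3\eta)$. The sum is thus the integrand of \eqref{eq:a} with the
potential \eqref{eq:V}.
\end{proof}

\subsection{Factorization of the Laplacian}

Define
\[
 \cT(v,f)=(v-\nabla f,\ \dv v),\qquad T_\xi(v,f)=(-f\xi,\ \xi\cdot v),
\]
so that $T_\xi$ is the symbol of the first-order part of $\cT$. Substitution
in \eqref{eq:D} gives
\begin{equation}\label{eq:factor}
 \cD\cT=\cT\cD=\Delta I_{n+1}.
\end{equation}
Every solution of $(\cD+V)Z=0$ consequently satisfies
\begin{equation}\label{eq:laplace}
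 \Delta Z+\cT(VZ)=0,
\end{equation}
and both of its components belong to $H^1_{\rm loc}$. For a null vector
$\theta$, the range of $T_\theta$ is contained in
\[
 E_\theta=\{(U,\Pi)\in\C^n\times\C:\theta\cdot U=0\}.
\]
Since null vectors span $\C^n$, the spaces $E_\theta$ together span
$\C^{n+1}$.

\section{Right inverses and complex geometrical optics solutions}
\label{sec:cgo}

In this section $V$ is a bounded matrix function on $\R^n$. Fix a normalized
null vector $\theta$, and rotate coordinates so that
$\operatorname{Re}\theta=e_1$. We write $\|\cdot\|$ for the $L^2$ norm and
\[
 \|f\|_\tau=\|e^{-\tau\theta\cdot x}f\|_{L^2(B)}.
\]

\subsection{Weighted estimates}

\begin{lemma}\label{lem:G}
Let $M\ge1$, $\tau\ge4MR$ and $\psi=\pm\tau x_1+Mx_1^2/2$. There is a bounded
linear map $\cG:L^2(B)\to H^2(B)$ such that $\Delta\cG=I$ and
\[
 \tau\|e^{-\psi}\cG f\|+\|e^{-\psi}\nabla\cG f\|
 \le CM^{-1/2}\|e^{-\psi}f\|,
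\]
with $C$ independent of $M$ and $\tau$.
\end{lemma}

\begin{proof}
By reflection we may take the plus sign. Extend $f$ by zero to
$J\times\R^{n-1}$, where $J=(-2R,2R)$. On $J$ we have $\psi'\ge\tau/2$. Take
the Fourier transform in the last $n-1$ variables, and let $k$ be the length
of the frequency. Then $e^{-\psi}\Delta e^{\psi}$ becomes $L_+L_-$, where
$L_\pm=\partial_1+\psi'\pm k$.

Integration from the left endpoint of $J$ gives a right inverse of $L_+$ with
norm at most $(\tau/2+k)^{-1}$ on $L^2(J)$. For $\varphi\in H^1_0(J)$,
\[
 \|L_-^*\varphi\|^2=\|\varphi'\|^2+\|(\psi'-k)\varphi\|^2+M\|\varphi\|^2 .
\]
By duality, the solution of least norm gives a right inverse of $L_-$ with
norm at most $M^{-1/2}$. Both inverses depend continuously on $k$.

Let $F$ be the transform of $e^{-\psi}f$, and use these inverses to solve
$L_+g=F$ and $L_-v=g$. Then $(\tau+k)\|v\|\le2M^{-1/2}\|F\|$. Since
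$(\partial_1+\psi')v=kv+g$, also $\|(\partial_1+\psi')v\|\le3M^{-1/2}\|F\|$.
Define $\cG f$ as $e^\psi$ times the inverse transform of $v$. Plancherel's
theorem gives the estimate, and interior regularity gives $\cG f\in H^2(B)$.
\end{proof}

\begin{proposition}\label{prop:estimates}
The following statements hold for all large $\tau$, with $C$ independent
of~$\tau$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item There is a bounded linear map $L^2(B;\C^{n+1})\ni Y\mapsto
Z=(u,p)\in\cX(B)$ such that $(\cD+V)Z=Y$ and
$\|Z\|_\tau+\|\curl u\|_\tau\le C\|Y\|_\tau$.
\item Suppose $Z,Y_0,Y_1\in L^2$ have compact support in $B$ and
$\Delta Z+\cT(VZ)=Y_0+\cT Y_1$. Then
$\|Z\|_\tau\le C(\tau^{-1}\|Y_0\|_\tau+\|Y_1\|_\tau)$.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) Use Lemma~\ref{lem:G} with the plus sign. For the norm
$\|e^{-\psi}\cdot\|$, the operator $\cT\cG$ has norm $O(M^{-1/2})$. Fix $M$ so
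that $V\cT\cG$ has norm at most $1/2$, and put
\[
 Z=\cT\cG(I+V\cT\cG)^{-1}Y.
\]
This solves the equation by \eqref{eq:factor}. The curl of $v-\nabla f$ is
$\curl v$, so it involves only first derivatives of $\cG$ and obeys the same
bound. For fixed $M$, the norms $\|e^{-\psi}\cdot\|$ and $\|\cdot\|_\tau$ are
equivalent uniformly in $\tau$.

(b) Use the minus sign. For $\varphi\in L^2(B;\C^{n+1})$,
\[
 \langle Z,\varphi\rangle=\langle Z,\Delta\cG\varphi\rangle
 =\langle Y_0,\cG\varphi\rangle+\langle Y_1-VZ,\cT^T\cG\varphi\rangle .
\]
Hence
$\|e^\psi Z\|\le CM^{-1/2}\bigl(\tau^{-1}\|e^\psi Y_0\|
+\|e^\psi(Y_1-VZ)\|\bigr)$. A large fixed $M$ absorbs the term $VZ$.
\end{proof}

\subsection{Two families of exact solutions}

\begin{proposition}\label{prop:cgo}
Let $2B=\{|x|<2R\}$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item Suppose $A\in L^\infty(2B;E_\theta)$ and $(2D_\theta+T_\theta V)A=0$.
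Then $(\cD+V)Z_\tau=0$ has solutions in $\cX(B)$ such that
$e^{-\tau\theta\cdot x}Z_\tau\to A$ in $L^2(B)$ as $\tau\to\infty$.
\item Suppose $\Phi=(X,f)\in L^\infty(2B;\C^{n+1})$ and
$(2D_\theta+VT_\theta)\Phi=0$. Then there are solutions
$Z_\tau=(u_\tau,p_\tau)\in\cX(B)$ such that, in $L^2(B)$,
\[
 e^{-\tau\theta\cdot x}Z_\tau\to T_\theta\Phi,\qquad
 e^{-\tau\theta\cdot x}\curl u_\tau\to\theta\times X .
\]
\end{enumerate}
\end{proposition}

\begin{proof}
A subscript $\delta$ denotes mollification at scale $\delta$.

(a) Write $A_\delta=(U,\Pi)$ and $(VA)_\delta=(F,g)$. Near $\overline B$ these
functions are smooth, and
\[
 \theta\cdot U=0,\qquad 2D_\theta U=g\theta,\qquad
 2D_\theta\Pi=-\theta\cdot F .
\]
The operator $D_\theta$ is a Cauchy--Riemann operator on a family of parallel
planes. A cutoff and the planar Cauchy transform therefore solve
$2D_\theta f=-g$ smoothly near $\overline B$. The field $X_0=U+f\theta$
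satisfies $\theta\cdot X_0=0$ and $D_\theta X_0=0$. Next solve
$2D_\theta\widetilde X=-F-\Delta X_0$. The function
$r=\Pi-\dv X_0-\theta\cdot\widetilde X$ satisfies $D_\theta r=0$. Since
$\theta\cdot\overline\theta=2$, the field
$X_1=\widetilde X+r\overline\theta/2$ obeys
\[
 2D_\theta X_1+\Delta X_0=-F,\qquad \dv X_0+\theta\cdot X_1=\Pi .
\]
Set
\[
 Z^{\rm app}=\cT\Bigl(e^{\tau\theta\cdot x}
 \bigl(X_0+\tau^{-1}X_1,\ \tau^{-1}f\bigr)\Bigr).
\]
The preceding identities and \eqref{eq:factor} give, in $L^2(B)$,
\begin{align*}
 e^{-\tau\theta\cdot x}Z^{\rm app}&=A_\delta+O_\delta(\tau^{-1}),\\
 e^{-\tau\theta\cdot x}(\cD+V)Z^{\rm app}
 &=VA_\delta-(VA)_\delta+O_\delta(\tau^{-1}).
\end{align*}
If $\delta=\delta(\tau)$ tends to zero slowly enough, the right sides tend to
$A$ and $0$. Proposition~\ref{prop:estimates}(a) removes the residual by a
correction that is $o(1)$ in $\|\cdot\|_\tau$.

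(b) Take $Z^{\rm app}=\tau^{-1}\cT(e^{\tau\theta\cdot x}\Phi_\delta)$. After
multiplication by $e^{-\tau\theta\cdot x}$, this field, the curl of its vector
component, and its residual are
\[
 T_\theta\Phi_\delta,\qquad \theta\times X_\delta,\qquad
 VT_\theta\Phi_\delta-(VT_\theta\Phi)_\delta,
\]
up to $O_\delta(\tau^{-1})$. We conclude as before, using also the bound for
the curl of the correction.
\end{proof}

\section{Boundary determination and a common exterior extension}
\label{sec:boundary}

Suppose two forms $\mathfrak b_1,\mathfrak b_2$ have the same Cauchy data. Let
$Z$ be a solution for $\mathfrak b_1$, and let $Z'$ be a solution for the
transpose of $\mathfrak b_2$. Choose a solution $\widetilde Z$ for
$\mathfrak b_2$ with the Cauchy pair of $Z$. Since
$\widetilde Z-Z\in\cX_0(\Omega)$,
\begin{equation}\label{eq:green}
 \mathfrak b_1(Z,Z')=\mathfrak b_2(\widetilde Z,Z')=\mathfrak b_2(Z,Z').
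\end{equation}
Transposition replaces $V$ by $V^T$ in \eqref{eq:a} and $\rho$ by $\rho^T$ in
\eqref{eq:b}.

We also need the following consequence of Proposition~\ref{prop:estimates}:
\begin{equation}\label{eq:onto}
 \cD+V:\cX(\Omega)\to H^{-1}(\Omega;\C^n)\times L^2(\Omega)
 \quad\text{has a bounded right inverse.}
\end{equation}
Indeed, given $(F,g)$, solve $\Delta v=F$ in $H^1_0(\Omega)$. Then
$(\cD+V)\cT(v,0)-(F,g)\in L^2(\Omega)$. Extend this error and $V$ by zero, and
apply Proposition~\ref{prop:estimates}(a) with one fixed $\tau$.

\subsection{Singular solutions}

By Rademacher's theorem, $\partial\Omega$ has a tangent plane at a dense set
of points. Let $x_0$ be such a point, $\nu$ the outward normal there, and
$\mathbb H=\{y:y\cdot\nu<0\}$. As $\delta\downarrow0$, the indicator function
of $(\Omega-x_0)/\delta$ tends to that of $\mathbb H$ almost everywhere, and
this set eventually avoids the ball $|y-\nu|<1/2$. This justifies the uses of
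dominated convergence below.

The function $\chi(y)=(\nu\cdot\nabla)^2|y-\nu|^{2-n}$ is real, harmonic away
from $\nu$, and homogeneous of degree $-n$ about $\nu$. It is nonzero and
decays at infinity, so the matrix
\[
 \Sigma=\int_{\mathbb H}\nabla\chi\otimes\nabla\chi\,dy
\]
is positive definite. Let $V$ be Lipschitz, and let $d_0$ be the lower right
entry of $V(x_0)$. We use two types of model fields $(u,p)$:
\begin{align*}
 \text{(S)}\qquad&(S\nabla\chi,\ 0),
   &&\text{where $S=I$ or $S^T=-S$},\\
 \text{(P)}\qquad&\cT\bigl(\chi e_j,\ -\tfrac12d_0(y-\nu)_j\chi\bigr),
   &&\text{for which $p=\partial_j\chi$}.
\end{align*}
Both satisfy $\cD(u,p)+(0,d_0p)=0$; for (P) this follows from
\eqref{eq:factor}. Put
\[
 Z^\delta=(u^\delta,p^\delta)
 =\delta^{-n/2}\bigl(u,\ \delta^{-1}p\bigr)\Bigl(\frac{x-x_0}{\delta}\Bigr).
\]
By homogeneity, $u^\delta$ and
$(\delta+|x-x_0|)(\nabla u^\delta,p^\delta)$ are bounded in $L^2(\Omega)$.

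\begin{lemma}\label{lem:singular}
The equation $(\cD+V)Z=0$ has solutions $Z^\delta+Y^\delta$ with $Y^\delta$
bounded in $\cX(\Omega)$. For type \textup{(S)}, moreover, $Y^\delta\to0$ in
$L^2(\Omega;\C^n)\times L^2_{\rm loc}(\Omega)$.
\end{lemma}

\begin{proof}
The residual of $Z^\delta$ is $VZ^\delta-(0,d_0p^\delta)$. Its scalar
component is bounded in $L^2$ because $V$ is Lipschitz. Its vector component
is bounded in $H^{-1}$, because $p^\delta$ is either zero or a derivative of a
family bounded in $L^2$. Thus \eqref{eq:onto} supplies $Y^\delta$.

For type (S), the residual tends weakly to zero in $L^2$. Hence
$Y^\delta\rightharpoonup0$ in $\cX(\Omega)$. By \eqref{eq:laplace}, the scalar
component of $Y^\delta$ is bounded in $H^1_{\rm loc}(\Omega)$. Rellich's
theorem gives the stated convergence.
\end{proof}

\subsection{Boundary values}

\begin{proposition}\label{prop:bdV}
Under the hypotheses of Theorem~\ref{thm:potential}, $V_1=V_2$ on
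$\partial\Omega$.
\end{proposition}

\begin{proof}
Write $V_1-V_2=\bigl(\begin{smallmatrix}N&b\\c^T&d\end{smallmatrix}\bigr)$.
Let $(u,p)$ and $(u',p')$ be exact solutions from Lemma~\ref{lem:singular} for
$V_1$ and $V_2^T$, respectively. By \eqref{eq:green},
\begin{equation}\label{eq:greenV}
 \int_\Omega\bigl[Nu\cdot u'+p\,b\cdot u'+p'\,c\cdot u+d\,pp'\bigr]dx=0 .
\end{equation}
Take both solutions of type (P), with the same $j$, and multiply by
$\delta^2$. The limit is $d(x_0)\Sigma_{jj}=0$. Hence $d=0$ on
$\partial\Omega$.

Next take the first solution of type (S) with $S=I$, and the second of type
(P). Now $p$ and $dp'$ are bounded in $L^2$, so all terms of \eqref{eq:greenV}
but the third are $O(1)$. Multiplication by $\delta$ gives
$(\Sigma c(x_0))_j=0$ for every $j$. Hence $c=0$ on $\partial\Omega$.
Exchanging the types gives $b=0$ there.

Finally take both solutions of type (S), with matrices $S$ and $S'$. Then
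$p,p'$ are bounded in $L^2$ and tend to zero locally in $\Omega$, whereas
$b,c,d$ are continuous and vanish on $\partial\Omega$. The last three terms of
\eqref{eq:greenV} tend to zero, and we obtain
\[
 \int_{\mathbb H}N(x_0)S\nabla\chi\cdot S'\nabla\chi\,dy=0 .
\]
Use an orthonormal basis in which $\Sigma$ is diagonal, and put
$S_{ik}=e_i\otimes e_k-e_k\otimes e_i$. For distinct $i,j,k$, the choice
$S=S_{ik}$, $S'=S_{jk}$ gives $\Sigma_{kk}N_{ji}(x_0)=0$. The choice
$S=S'=S_{ik}$ gives
\[
 \frac{N_{ii}(x_0)}{\Sigma_{ii}}+\frac{N_{kk}(x_0)}{\Sigma_{kk}}=0
 \qquad(i\ne k).
\]
Since $n\ge3$, it follows that $N(x_0)=0$.
\end{proof}

\begin{proposition}\label{prop:bdmu}
Two admissible media with the same Cauchy data satisfy \eqref{eq:match}.
\end{proposition}

\begin{proof}
Let $u^\delta$ be the rescaled model of type (S) with $S=I$. It is real,
harmonic and divergence free, and its gradient is symmetric. For
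$(w',P')\in\cX_0(\Omega)$ we therefore have
\[
 \mathfrak b\bigl((u^\delta,0),(w',P')\bigr)
 =\int_\Omega\bigl[2(\mu-\mu(x_0))\nabla u^\delta:\nabla w'
   -\omega^2\rho u^\delta\cdot w'\bigr]dx .
\]
This functional is bounded uniformly in $\delta$. By
Lemma~\ref{lem:reduction} and \eqref{eq:onto}, every admissible medium has
solutions $(u^\delta,0)+O(1)$ in $\cX(\Omega)$. Insert such solutions in
\eqref{eq:green}, and put $\gamma=\mu_1-\mu_2$. The result is
\[
 \int_\Omega\gamma\,|\nabla u^\delta|^2dx
 =O\bigl(1+\|\gamma\nabla u^\delta\|\bigr).
\]
Multiplication by $\delta^2$ gives $\gamma(x_0)=0$, so $\gamma=0$ on
$\partial\Omega$. The right side is then $O(1)$, and $\nabla\gamma(x_0)$ is a
multiple of $\nu$. Multiplication by $\delta$ gives
\[
 \partial_\nu\gamma(x_0)\int_{\mathbb H}(y\cdot\nu)|\nabla^2\chi|^2dy=0 .
\]
The integral is negative, so $\nabla\gamma(x_0)=0$. Density of the points
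$x_0$ completes the proof.
\end{proof}

\subsection{Transfer of solutions}\label{sub:transfer}

Assume the hypotheses of Theorem~\ref{thm:potential}. Extend $V_1$ to a
bounded Lipschitz function on $\R^n$, and set $V_2=V_1$ outside $\Omega$. By
Proposition~\ref{prop:bdV}, $V_2$ is Lipschitz on $\R^n$ as well.

Let $Z_1\in\cX(B)$ solve $(\cD+V_1)Z_1=0$. Inside $\Omega$, replace $Z_1$ by a
solution for $\mathfrak a_{V_2}$ with the same Cauchy pair. Equality of the
traces shows that the resulting field $Z_2$ lies in $\cX(B)$. Equality of the
conormal data shows that the contribution of $\Omega$ to the weak equation in
$B$ is unchanged. Thus
\begin{equation}\label{eq:transfer}
 (\cD+V_2)Z_2=0\quad\text{in }B,\qquad
 Z_2=Z_1\quad\text{in }B\setminus\overline\Omega .
\end{equation}
We call $Z_2$ a \emph{transfer} of $Z_1$.

\section{Transport frames and relative transport}\label{sec:transport}

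\subsection{Transport equations on parallel planes}

For a normalized null vector $\theta$, choose orthonormal coordinates
$x=(z,t)\in\C\times\R^{n-2}$ with $z=x_1+ix_2=\theta\cdot x$. Then
$2D_\theta=4\partial_{\bar z}$. Let $D$ be the disk $|z|<2R$.

\begin{lemma}\label{lem:planar}
Let $\cA$ be a bounded Lipschitz square matrix function on $\R^n$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item If $Y\in L^2$ has compact support in $B$ and $D_\theta Y\in L^2$, then
$\|Y\|\le C\|(2D_\theta+\cA)Y\|$. The constant depends only on $R$ and on a
bound for $\cA$.
\item Every $t_0$ has a neighborhood $J$ for which $(2D_\theta+\cA)\Psi=0$ has
an invertible matrix solution on $D\times J$. Both $\Psi$ and $\Psi^{-1}$ are
bounded, Lipschitz in $t$, and in $H^1$.
\item For each vector function $\varphi\in C_c^\infty(\R^n)$, the equation
$(2D_\theta+\cA)\psi=\varphi$ has a solution in $H^1(B)$.
\end{enumerate}
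\end{lemma}

\begin{proof}
(a) For smooth $Y$, put $v=e^{Mx_1^2/2}Y$. Then
\[
 \|e^{Mx_1^2/2}D_\theta Y\|^2
 =\|\partial_1v\|^2+\|(i\partial_2-Mx_1)v\|^2+M\|v\|^2\ge M\|v\|^2 .
\]
The inequality extends by mollification, and a large $M$ absorbs $\cA Y$.

(b) Let $\mathscr C$ be convolution in $z$ with $1/(4\pi z)$, so that
$2D_\theta\mathscr C=I$. For a disk $D'$ of radius $r$, the operator
$\mathscr C\mathbf1_{D'}$ maps $L^\infty(D')$ into $C(\overline{D'})$ with
norm $O(r)$. It also maps $L^2(D')$ into $H^1(D')$.

Fix $t=t_0$. On each sufficiently small disk $D'$, the equation
$\Psi=I-\mathscr C(\mathbf1_{D'}\cA\Psi)$ has an invertible solution, given by
a Neumann series. For two such solutions, $\Psi^{-1}\widetilde\Psi$ is
holomorphic on the overlap. These transition matrices define a holomorphic
vector bundle on $\C$. Every holomorphic vector bundle on a noncompact Riemann
surface is trivial \cite[Theorem~30.4]{Forster}. The local solutions can
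therefore be multiplied on the right by invertible holomorphic matrices so
that they join to a continuous invertible solution
$\Psi_0\in H^1_{\rm loc}(\C)$.

For $t$ near $t_0$, set $\Psi=\Psi_0X$, where
\[
 X=I-\mathscr C\Bigl(\mathbf1_D\Psi_0^{-1}
 \bigl(\cA(\cdot,t)-\cA(\cdot,t_0)\bigr)\Psi_0X\Bigr).
\]
The operator on the right has norm $O(|t-t_0|)$ on $L^\infty(D)$ and is
Lipschitz in $t$. On a small neighborhood $J$, the solution satisfies
$|X-I|\le1/2$, is Lipschitz in $t$, and is bounded in $H^1(D)$.

(c) Choose finitely many such pairs $(J_k,\Psi_k)$ and real functions
$\vartheta_k\in C_c^\infty(J_k)$ with
\begin{equation}\label{eq:partition}
 \sum_k\vartheta_k(t)^2=1\qquad(|t|\le R).
\end{equation}
Then $\psi=\sum_k\vartheta_k^2\Psi_k\mathscr C(\mathbf1_D\Psi_k^{-1}\varphi)$
is a solution.
\end{proof}

The columns of $\vartheta_k\Psi_k$, extended by zero, are bounded solutions on
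$2B$. They span the fiber at each point of $B$. Hence a matrix function that
annihilates all bounded solutions vanishes almost everywhere in $B$.

\subsection{Holomorphic dependence on the direction}

Let $V_1,V_2$ be the extensions of Subsection~\ref{sub:transfer}. The two
families in Proposition~\ref{prop:cgo} correspond to the two choices
\begin{equation}\label{eq:choices}
 (F_\theta,\cA_\theta)=(E_\theta,\ T_\theta V_1)
 \qquad\text{and}\qquad
 (F_\theta,\cA_\theta)=(\C^{n+1},\ V_1T_\theta).
\end{equation}
An \emph{amplitude} is a solution $A\in L^\infty(2B;F_\theta)$ of
$(2D_\theta+\cA_\theta)A=0$.

\begin{proposition}\label{prop:relative}
Make one of the choices \eqref{eq:choices}. Let $\cB_\theta(x)$ be a square
matrix of size $n+1$ that is a homogeneous polynomial of degree $j$ in
$\theta$, with bounded coefficients supported in $\overline\Omega$. Suppose
that, for every normalized $\theta$ and every amplitude $A$, the equation
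\[
 (2D_\theta+T_\theta V_2)Y=\cB_\theta A
\]
has an $L^2$ solution supported in $\overline\Omega$. Then for every null
vector $\theta$ there is a unique
$K_\theta\in L^2(\R^n;\operatorname{Hom}(F_\theta,\C^{n+1}))$, supported in
$\overline\Omega$, such that
\begin{equation}\label{eq:K}
 2D_\theta K_\theta+T_\theta V_2K_\theta-K_\theta\cA_\theta=\cB_\theta
 \qquad\text{on }F_\theta .
\end{equation}
The solution above is $Y=K_\theta A$. For each scalar test function $\varphi$,
the map $\theta\mapsto\int K_\theta\varphi\,dx$ is holomorphic on the manifold
of null vectors and homogeneous of degree $j-1$.
\end{proposition}

\begin{proof}
Let $\theta$ be normalized.Take frames $\Psi_k$ for $2D_\theta+\cA_\theta$ and functions $\vartheta_k$
satisfying \eqref{eq:partition}. Let $Y_k$ be the matrix of solutions
corresponding to the columns of $\vartheta_k\Psi_k$. By the product rule,
$K_\theta=\sum_k\vartheta_kY_k\Psi_k^{-1}$ solves \eqref{eq:K}. Rescaling
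gives a solution for every null vector. Lemma~\ref{lem:planar}(a) gives
uniqueness, the formula $Y=K_\theta A$, and a locally uniform bound for
$\|K_\theta\|$. Uniqueness also implies $K_{c\theta}=c^{j-1}K_\theta$ for
$c\in\C\setminus\{0\}$.

Near a null vector $\theta_0$, choose a basis of $F_\theta$ that is
holomorphic in $\theta$ and independent of $x$. In this basis \eqref{eq:K}
reads $L_\theta K_\theta=\cB_\theta$, where $L_\theta-2D_\theta$ is a
multiplication operator, Lipschitz in $x$ and holomorphic in $\theta$. Any
weak limit of $K_\theta$ as $\theta\to\theta_0$ solves the equation at
$\theta_0$. Hence $K_\theta$ is weakly continuous.

Let $\varphi$ be a matrix of test functions. Lemma~\ref{lem:planar}(c),
applied in the direction $-\theta_0$, gives $\psi\in H^1(B)$ with
$L_{\theta_0}^T\psi=\varphi$. Then
\[
 \langle K_\theta-K_{\theta_0},\varphi\rangle
 =\langle\cB_\theta-\cB_{\theta_0},\psi\rangle
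 -\bigl\langle K_\theta,(L_\theta-L_{\theta_0})^T\psi\bigr\rangle .
\]
The function $(L_\theta-L_{\theta_0})^T\psi$ is holomorphic in $\theta$ with
values in $L^2(B)$, and it vanishes at $\theta_0$. By weak continuity of
$K_\theta$, the right side is complex differentiable at $\theta_0$.
\end{proof}

\subsection{Holomorphic functionals on the amplitude spaces}

The null directions form a smooth, compact, connected quadric
$\mathscr Q\subset\mathbb P^{n-1}$. A holomorphic function of $\theta$ that is
homogeneous of degree zero is therefore constant.

Suppose $n=3$ and $\theta\cdot U=0$. Then $\theta\times(\theta\times U)=0$, so
the identity
\begin{equation}\label{eq:ell}
 \theta\times U=\ell_\theta(U)\,\theta
\end{equation}
defines a functional $\ell_\theta$ on $\theta^\perp=\{U:\theta\cdot U=0\}$. It
is nonzero, holomorphic and of degree zero in $\theta$, and it satisfies
$\ell_\theta(\theta)=0$. For $n\ge4$ we set $\ell_\theta=0$.

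\begin{lemma}\label{lem:sections}
Let $k_\theta$ be a holomorphic family of linear functionals on $E_\theta$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item If $k_\theta$ is homogeneous of degree $-1$, then $k_\theta=0$.
\item If $k_\theta$ is homogeneous of degree $0$, then
$k_\theta(U,\Pi)=m\Pi+a\cdot U+\sigma\ell_\theta(U)$ for constants
$m,\sigma\in\C$ and $a\in\C^n$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Each function $\theta_jk_\theta(0,1)$ is constant. It vanishes at a null
vector with $\theta_j=0$, so $k_\theta(0,1)=0$. For a skew matrix $S$, the
function $k_\theta(S\theta,0)$ is also constant. Let $i,j,l$ be distinct, and
take
\[
 \theta_0=e_i\pm\sqrt{-1}\,e_l,\qquad
 S=\theta_0\otimes e_j-e_j\otimes\theta_0 .
\]
Since $S\theta_0=0$, the constant is zero for these $S$. They span all skew
matrices. Finally, every $U\in\theta^\perp$ has the form $S\theta$ with $S$ a
multiple of $U\otimes\overline\theta-\overline\theta\otimes U$.

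(b) The value $k_\theta(0,1)$ is constant. The restriction of $k_\theta$ to
$\theta^\perp$ is a section of the bundle $\mathscr F$ with fibers
$(\theta^\perp)^*=\C^n/\C\theta$. Consider the exact sequences
\begin{gather*}
 0\to\mathcal O_{\mathscr Q}(-1)\to\mathcal O_{\mathscr Q}^{\,n}
   \to\mathscr F\to0,\\
 0\to\mathcal O_{\mathbb P^{n-1}}(-3)\to\mathcal O_{\mathbb P^{n-1}}(-1)
   \to\mathcal O_{\mathscr Q}(-1)\to0 .
\end{gather*}
The bundle $\mathcal O_{\mathbb P^{n-1}}(-1)$ has no cohomology. The space
$H^2(\mathbb P^{n-1},\mathcal O(-3))$ has dimension one for $n=3$ and is zero
for $n\ge4$ \cite[Chapter~I, \S1.1]{OSS}. By the second sequence, this space
is $H^1(\mathscr Q,\mathcal O(-1))$. By the first, the sections
$U\mapsto a\cdot U$ have codimension at most one in $H^0(\mathscr Q,\mathscr F)$
for $n=3$, and they are all the sections for $n\ge4$. For $n=3$, the section
$\ell_\theta$ is not of this form, because $\ell_\theta(\theta)=0$ for every
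$\theta$ would force $a=0$.
\end{proof}

\section{Rigidity of the matrix potential}\label{sec:rigidity}

We keep the setting of Subsection~\ref{sub:transfer} and write
\[
 V_j=\begin{pmatrix}N_j&b_j\\c_j^T&d_j\end{pmatrix},\qquad j=1,2.
\]
Thus
\begin{equation}\label{eq:TV}
 T_\xi V_j(U,\Pi)=\bigl(-(c_j\cdot U+d_j\Pi)\,\xi,\ \
 \xi\cdot N_jU+(\xi\cdot b_j)\Pi\bigr).
\end{equation}

\subsection{Comparison at the leading order}

\begin{lemma}\label{lem:leading}
There are a function $m$ and a vector field $a$ of class $W^{2,\infty}$, a
bounded function $\phi$, and, if $n=3$, a bounded vector field $q$, with the
following properties. The functions $m-1,a,\phi,q$ are supported in
$\overline\Omega$. For the matrix $G(U,\Pi)=(U,\ m\Pi+a\cdot U)$, the last
rows of $V_2G$ and $V_1$ agree, and
\begin{equation}\label{eq:symbol}
 (2D_\xi G+T_\xi V_2G-GT_\xi V_1)(U,\Pi)
 =\bigl(0,\ \phi\,\xi\cdot U-q\cdot(\xi\times U)\bigr)
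\end{equation}
for all $\xi,U\in\C^n$ and $\Pi\in\C$.
\end{lemma}

\begin{proof}
\emph{The relative transport.}
Make the first choice in \eqref{eq:choices}. For an amplitude $A$, let $Z_1$
be the solution from Proposition~\ref{prop:cgo}(a), and let $Z_2$ be a
transfer. By \eqref{eq:laplace},
\[
 \Delta(Z_2-Z_1)+\cT\bigl(V_2(Z_2-Z_1)\bigr)=\cT\bigl((V_1-V_2)Z_1\bigr).
\]
Proposition~\ref{prop:estimates}(b) shows that
$e^{-\tau\theta\cdot x}(Z_2-Z_1)$ is bounded in $L^2$. Let $Y$ be a weak limit
along a subsequence; it is supported in $\overline\Omega$. Multiply the
equation by $\tau^{-1}e^{-\tau\theta\cdot x}$ and pass to the limit in
distributions. This gives
\[
 (2D_\theta+T_\theta V_2)Y=T_\theta(V_1-V_2)A .
\]
Proposition~\ref{prop:relative} now gives a family $K_\theta$ of degree zero.

Let $K_\theta^u$ be the vector component of $K_\theta$. The vector component
of the last equation shows that $D_\theta(K^u_\theta A)$ is parallel to
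$\theta$. Hence $\theta\wedge K^u_\theta A$ has compact support and is
annihilated by $D_\theta$, so it is zero. Thus $K^u_\theta=\theta k_\theta$,
where $k_\theta$, after integration against any test function, is holomorphic
of degree $-1$. Lemma~\ref{lem:sections}(a) gives $K^u_\theta=0$. Part (b) of
the same lemma applies to the scalar component, and yields
\[
 H_\theta(U,\Pi):=(I+K_\theta)(U,\Pi)
 =\bigl(U,\ m\Pi+a\cdot U+\sigma\ell_\theta(U)\bigr).
\]
We take $\sigma=0$ for $n\ge4$. The coefficients $m-1,a,\sigma$ are linear
combinations of finitely many values of $K_\theta$. They are therefore $L^2$
functions supported in $\overline\Omega$.

\emph{The coefficient equations.}
Equation \eqref{eq:K} says that
$2D_\theta H_\theta+T_\theta V_2H_\theta-H_\theta T_\theta V_1=0$ on
$E_\theta$. Use \eqref{eq:TV}. The vector component, evaluated at $(0,1)$ and
at $(\theta,0)$, gives
\begin{equation}\label{eq:lastrow}
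 d_2m=d_1,\qquad c_2+d_2a=c_1 .
\end{equation}
This is the equality of the last rows. By \eqref{eq:ell} and
$\ell_\theta(\theta)=0$, the scalar component is
\begin{equation}\label{eq:scalarrow}
 \theta\cdot\bigl(2\nabla m+m(b_2-b_1)+d_1a\bigr)\Pi
 +\theta\cdot LU+q\cdot(\theta\times U)=0,
\end{equation}
where
\[
 L_{ij}=2\partial_ia_j+(N_2-mN_1+b_2\otimes a+a\otimes c_1)_{ij},\qquad
 q=2\nabla\sigma+\sigma b_2 .
\]
A matrix $X$ with $\theta\cdot XU=0$ for all null $\theta$ and all
$U\in\theta^\perp$ is scalar. Indeed, every null vector is then an eigenvector
of $X^T$, and it suffices to test the vectors $e_i\pm\sqrt{-1}\,e_j$. Hence
\eqref{eq:scalarrow} is equivalent to
\begin{equation}\label{eq:over}
 2\nabla m+m(b_2-b_1)+d_1a=0,\qquad
 L_{ij}+\epsilon_{ijk}q_k=\phi\,\delta_{ij}
\end{equation}
for a distribution $\phi$, which vanishes outside $\overline\Omega$. Repeated
indices are summed.

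\emph{Regularity.}
Put $y=(m,a,\sigma)$. The equations \eqref{eq:over} have the form
\begin{equation}\label{eq:Gamma}
 \nabla m=\Gamma_0,\qquad
 2\partial_ia_j+2\epsilon_{ijk}\partial_k\sigma-\phi\,\delta_{ij}=\Gamma_{ij},
\end{equation}
where $\Gamma_0$ and $\Gamma_{ij}$ are affine functions of $y$ with Lipschitz
coefficients. If $n\ge4$, then
\[
 \partial_l\Gamma_{ij}-\partial_i\Gamma_{lj}
 =\delta_{lj}\partial_i\phi-\delta_{ij}\partial_l\phi,
\]
and the choice $j=l\ne i$ determines $\partial_i\phi$. If $n=3$, then
\[
 \epsilon_{rli}\partial_l\Gamma_{ij}
 =2(\delta_{rj}\Delta\sigma-\partial_r\partial_j\sigma)
  -\epsilon_{rlj}\partial_l\phi .
\]
The part symmetric in $r,j$ determines $\nabla^2\sigma$, and the skew part
determines $\nabla\phi$. In either case, differentiation of \eqref{eq:Gamma}
shows that every second derivative of $y$ is a linear combination, with
constant coefficients, of first derivatives of $\Gamma_0$ and $\Gamma_{ij}$.

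Since $y\in L^2_{\rm loc}$, this first gives $\Delta y\in H^{-1}_{\rm loc}$,
and so $y\in H^1_{\rm loc}$. It also shows that $y\in W^{1,r}_{\rm loc}$
implies $y\in W^{2,r}_{\rm loc}$ for $2\le r\le\infty$. Finitely many Sobolev
embeddings give $y\in W^{2,\infty}$. In particular, $\phi$ and $q$ are
bounded.

It remains to check \eqref{eq:symbol}. The vector component of its left side
vanishes by \eqref{eq:lastrow}. The scalar component equals
$\xi\cdot(2\nabla m+m(b_2-b_1)+d_1a)\Pi+\xi\cdot LU$, and \eqref{eq:over} puts
it in the stated form.
\end{proof}

\subsection{The equation for the remainder}

\begin{lemma}\label{lem:remainder}
There is a bounded matrix function $\cB$, supported in $\overline\Omega$, with
the following property. If $Z_1=(u_1,p_1)$ is any solution of the first system
in $B$ and $Z_2$ is a transfer, then $W=Z_2-GZ_1$ is supported in
$\overline\Omega$ and
\begin{equation}\label{eq:W}
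 \Delta W+\cT(V_2W)=\cB Z_1+(0,\ q\cdot\curl u_1).
\end{equation}
\end{lemma}

\begin{proof}
The support follows from \eqref{eq:transfer}. By \eqref{eq:laplace} for both
systems, the left side of \eqref{eq:W} equals
\[
 G\cT(V_1Z_1)-\cT(V_2GZ_1)-2\sum_j(\partial_jG)\partial_jZ_1-(\Delta G)Z_1 .
\]
Since $G\in W^{2,\infty}$ and $V_j\in W^{1,\infty}$, this is a first-order
operator applied to $Z_1\in H^1_{\rm loc}$. Its coefficients are bounded and
supported in $\overline\Omega$. By \eqref{eq:symbol}, its first-order part is
$(0,\,-\phi\dv u_1+q\cdot\curl u_1)$. The last row of $(\cD+V_1)Z_1=0$ reads
\begin{equation}\label{eq:div}
 \dv u_1=c_1\cdot u_1+(1+d_1)p_1,
\end{equation}
so the divergence term can be included in $\cB Z_1$.
\end{proof}

\begin{lemma}\label{lem:q}
If $n=3$, then $q=0$.
\end{lemma}

\begin{proof}
Make the second choice in \eqref{eq:choices}. For an amplitude $\Phi=(X,f)$,
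take $Z_1$ from Proposition~\ref{prop:cgo}(b). The right side of \eqref{eq:W},
multiplied by $e^{-\tau\theta\cdot x}$, converges in $L^2$ to
\[
 \cB_\theta\Phi:=\cB T_\theta\Phi+\bigl(0,\ q\cdot(\theta\times X)\bigr).
\]
By Proposition~\ref{prop:estimates}(b), the family
$\tau e^{-\tau\theta\cdot x}W$ is bounded in $L^2$. A weak limit $Y$ is
supported in $\overline\Omega$ and satisfies
$(2D_\theta+T_\theta V_2)Y=\cB_\theta\Phi$. Proposition~\ref{prop:relative}
gives a holomorphic family $K_\theta$ of degree zero. Since
$F_\theta=\C^4$ does not vary, $K_\theta=K$ is independent of $\theta$.

Let $X\in\theta^\perp$ be constant. Then $T_\theta(X,0)=0$, and \eqref{eq:K}
gives
\[
 (2D_\theta+T_\theta V_2)K(X,0)=\bigl(0,\ q\cdot(\theta\times X)\bigr).
\]
For $X=\theta$ the right side vanishes, so $K(\theta,0)=0$ by
Lemma~\ref{lem:planar}(a). As null vectors span $\C^3$, we get $K(X,0)=0$ for
all $X$. The displayed equation and \eqref{eq:ell} now give
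$(q\cdot\theta)\ell_\theta=0$ for every $\theta$. Hence $q=0$.
\end{proof}

\subsection{Comparison at the second order}

\begin{proof}[Proof of Theorem~\ref{thm:potential}]
By Lemma~\ref{lem:q}, the right side of \eqref{eq:W} is $\cB Z_1$ in every
dimension. Return to the first choice in \eqref{eq:choices}, and take $Z_1$
from Proposition~\ref{prop:cgo}(a) with amplitude $A$. As in the preceding
proof, $\tau e^{-\tau\theta\cdot x}W$ has a weak limit $Y$, supported in
$\overline\Omega$, and
\[
 (2D_\theta+T_\theta V_2)Y=\cB A .
\]
The matrix $\cB$ has degree zero in $\theta$. Proposition~\ref{prop:relative}
therefore gives a holomorphic family $K_\theta$ of degree $-1$. Each of its
rows vanishes by Lemma~\ref{lem:sections}(a). Equation \eqref{eq:K} then shows
that $\cB$ vanishes on every $E_\theta$, and so $\cB=0$.

Now let $Z_1$ be any solution of the first system in $B$, and let
$Z_2=(u_2,p_2)$ be a transfer. The right side of \eqref{eq:W} is zero, so
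$W=0$ by Proposition~\ref{prop:estimates}(b). Thus $Z_2=GZ_1$, and in
particular $u_2=u_1$. The last rows of the two systems are
\[
 p_j-\dv u_j+(V_jZ_j)_{n+1}=0,\qquad j=1,2.
\]
By \eqref{eq:lastrow}, $(V_2GZ_1)_{n+1}=(V_1Z_1)_{n+1}$. Hence $p_2=p_1$, and
$Z_2=Z_1$.

Subtracting the two systems gives $(V_1-V_2)Z_1=0$ for every solution $Z_1$.
By Proposition~\ref{prop:cgo}(a), $(V_1-V_2)A=0$ for every amplitude $A$.
Therefore $V_1-V_2$ vanishes on each $E_\theta$, and $V_1=V_2$.
\end{proof}

\section{Recovery of the elastic coefficients and completion of the proofs}
\label{sec:completion}

\begin{proof}[Proof of Theorem~\ref{thm:class}]
By Proposition~\ref{prop:bdmu}, condition \eqref{eq:match} is necessary.
Assume it. Then $s_1=s_2$ and $h_1=h_2$ on $\partial\Omega$. Let $V_j$ be the
potential \eqref{eq:V} of the $j$th medium. Lemma~\ref{lem:reduction} gives a
bijection between the Cauchy pairs of \eqref{eq:b} and those of
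$\mathfrak a_{V_j}$, and the formula for this bijection is the same for
$j=1,2$. By Theorem~\ref{thm:potential}, the two media have the same Cauchy
data if and only if $V_1=V_2$.

Equality of the last columns of $V_1$ and $V_2$ means that $\eta_1=\eta_2$ and
$(1-3\eta_1)(h_1-h_2)=0$. These are the first two conditions in
\eqref{eq:invariants}. They imply that $(1-3\eta_j)h_j\otimes h_j$ is
independent of $j$. Equality of the upper left blocks is then $Q_1=Q_2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:unique}]
(a) Suppose $\{\eta_1=1/3\}$ has empty interior, and a second medium has the
same data. By \eqref{eq:invariants} and continuity, $\mu_1/\mu_2$ is constant.
It equals one by \eqref{eq:match}. The equality $Q_1=Q_2$ then gives
$\rho_1=\rho_2$.

Conversely, suppose $\eta_1=1/3$ on a ball $B'\Subset\Omega$. Choose a nonzero
$\varphi\in C_c^\infty(B';\R)$ with $\varphi>-1$. Put $\eta_2=\eta_1$ and
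$s_2=(1+\varphi)s_1$, and define $\rho_2$ by the equation $Q_2=Q_1$. This is a
different admissible medium, and it has the same Cauchy data by
Theorem~\ref{thm:class}.

(b) and (c) In case (b), the matrix $\rho_1/\mu_1-\rho_2/\mu_2$ is scalar. In
case (c) it is zero, as we see by subtracting the identities $Q_1=Q_2$ at the
two frequencies. In both cases \eqref{eq:Q} shows that
$\nabla^2s_1/s_1-\nabla^2s_2/s_2=\kappa I$ for a Lipschitz function $\kappa$.
For $r=h_1-h_2$, this reads
\begin{equation}\label{eq:r}
 \nabla r=\kappa I-r\otimes h_1-h_2\otimes r .
\end{equation}
Fix $i\ne l$, and compute $\partial_l\partial_ir_i$ from \eqref{eq:r} in the
two possible orders, without summation. This gives
$|\partial_l\kappa|\le C(|r|+|\nabla r|)$ almost everywhere. Together with
\eqref{eq:r}, it shows that the Lipschitz function $y=(r,\kappa)$ satisfies
$|\nabla y|\le C|y|$ in $\Omega$.

By \eqref{eq:match}, $r=0$ on $\partial\Omega$. At a boundary point with a
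tangent plane, $\nabla r$ annihilates the tangent vectors, so \eqref{eq:r}
gives $\kappa=0$ there. Hence $y=0$ on $\partial\Omega$. The extension of $y$
by zero is Lipschitz on $\R^n$ and satisfies the same inequality. Gronwall's
lemma along almost every line in a fixed direction gives $y=0$. Thus
$\mu_1/\mu_2$ is constant, and the proof ends as in (a).
\end{proof}

\end{document}
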